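\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title{Positivity of Matrix Coefficient Integrals\\ over Reductive Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$, and let $\pi$ be an irreducible unitary representation of $G$ with real infinitesimal character. We prove that the Hermitian form $\int_H(\pi(h)v,w)\,dh$ is positive semidefinite whenever it converges absolutely on $K$-finite vectors. Nothing is assumed to be tempered, and multiplicities may be infinite. Without unitarity, we determine the signature of the integral from the Hodge filtration.

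Li and He used such integrals to construct unitary theta lifts for classical groups. For real infinitesimal character, our theorem proves the required positivity for every commuting pair of reductive subgroups, including the exceptional dual pairs, in the whole range of convergence.
\end{abstract}

\section{Introduction}

Let $G=K\exp\f p_0$ be a real reductive group with Cartan involution $\theta$. We assume that its identity component is a finite cover of the identity component of a real form of a connected complex reductive group $G_{\mb C}$. Real Lie algebras carry the subscript $0$ and their complexifications do not. A {\it reductive subgroup} is a closed subgroup
$$H=L\exp\f s_0,\qquad L=H\cap K,\qquad \f s_0=\f h_0\cap\f p_0,$$
such that $\f h$ is the Lie algebra of a connected algebraic subgroup $H_{\mb C}\subseteq G_{\mb C}$.

Let $\pi$ be an irreducible admissible representation of $G$ with Harish-Chandra module $V$. We call $\pi$ {\it $H$-integrable} if all its $K$-finite matrix coefficients restrict to functions in $L^1(H)$. If $\pi$ is also unitary, put
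$$(v,w)_H=\int_H(\pi(h)v,w)\,dh\qquad(v,w\in V).$$

Whether an integrable positive definite function has nonnegative integral is a question of Godement~\cite{go}. The answer is negative on every nonamenable group (see \cite[\S18.3]{dix}). Yet the construction of unitary representations by theta lifting depends on exactly this positivity. There $\pi$ is the tensor product of the oscillator representation with a representation of one member $H$ of a dual pair. Li~\cite{li} proved positivity in the stable range, and conjectured it in general. He~\cite{he} proved it under a growth condition, by first treating tempered $\pi$ when Harish-Chandra's function $\Xi$ is integrable on $H$. Harris, Li and Sun \cite[Theorem A.5]{hls} proved it for the tensor product of a tempered representation of $H$ with one whose coefficients are integrable against the $\Xi$-function of $H$. Barbasch, Ma, Sun and Zhu~\cite{bmsz} deduced the unitarity of classical theta lifts in their overconvergent range. Sakellaridis and Venkatesh~\cite{sakv} treated tempered representations and strongly tempered spherical subgroups.

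All of these arguments come down to a regular representation. Our main theorem needs no tempered factor.

\begin{thm}[Main Theorem]\label{main}
Let $H$ be a reductive subgroup of $G$. Let $\pi$ be an irreducible unitary representation of $G$ with real infinitesimal character. If $\pi$ is $H$-integrable, then $(,)_H$ is positive semidefinite.
\end{thm}

We deduce it from a signature theorem. Consider a vector space with an exhaustive increasing filtration by finite dimensional subspaces $F_p$, zero for $p\ll0$. We say that a Hermitian form {\it polarizes} the space if it is nondegenerate on every $F_p$ and is definite of sign $(-1)^p$ on $F_p\cap F_{p-1}^\perp$.

For connected $G$, an irreducible $V$ with real infinitesimal character has a Hodge filtration $F_\bullet V$ (\cite{sv}). It also has a Hermitian form $\la,\ra$ invariant under the compact form $\f u_0=\f k_0+i\f p_0$, the $c$-invariant form of~\cite{altv}. Both are recalled in Part I.

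\begin{thm}\label{sig}
Let $G$ and $H$ be connected. Let $V$ be irreducible and $H$-integrable, with real infinitesimal character, and not necessarily unitary. Put
$$\la v,w\ra_H=\int_H\la\pi(h)v,w\ra\,dh.$$
Let $I$ be the quotient of $V$ by the radical of this form, filtered by the images of the $F_pV$. Then $\la,\ra_H$ polarizes $I$.
\end{thm}

\noindent{\it Remarks:}
\begin{enumerate}
\item The subgroup $H$ need not be spherical or belong to a dual pair. The space $I$ is usually infinite dimensional.
\item Unipotent representations, minimal representations and cohomological representations have real infinitesimal character. We do not prove Theorem~\ref{main} for nonreal infinitesimal character. The earlier results allow it, so they are not all special cases of ours.
\item The proof uses a case of the conjecture of Schmid and Vilonen \cite[Conjecture 5.12]{sv}. Davis and Vilonen~\cite{dv} proved a weak form of that conjecture for Harish-Chandra modules. We need the strong form, for certain modules that are not $K$-equivariant, so we include a proof of that case.
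\end{enumerate}

Part I proves the Hodge--Riemann relations just mentioned. Part II rewrites $\la,\ra_H$ as an integral over the complex symmetric space $H_{\mb C}/L_{\mb C}$. Part III shows that $H$-integrability controls the integrand at the boundary of a compactification. Part IV proves the two theorems and applies them to theta lifts and to products of matrix coefficients.

\section{Part I: Hodge--Riemann Relations}

Until Section~\ref{pfmain}, the groups $G$ and $H$ are connected.

\subsection{Hodge Modules on the Flag Variety}

Let $U\subseteq G_{\mb C}$ be the compact form with Lie algebra $\f u_0$. Let $TN^+$ be a Borel subgroup with $T\cap U$ a maximal torus of $U$. Let $X=G_{\mb C}/TN^+$. Fix a real dominant weight $\lambda$, possibly singular.

A {\it twisted} $\mc D$-module on a variety over $X$ is a monodromic module of parameter $\lambda-\rho$ on the pullback of the torsor $G_{\mb C}/N^+\to X$ (see \cite[\S2]{dv}). A local section of the torsor turns it into an ordinary $\mc D$-module, and we compute locally in this way. On $X$ these are the $\mc D_\lambda$-modules of Beilinson and Bernstein. They have no higher cohomology.

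We use the polarized complex Hodge modules $(\mc N,F,S)$ of \cite{s1,ss}. Here $S$ is a Hermitian pairing with values in distributions. For the Iwasawa decomposition $g=u\exp(\xi)n$ of $G_{\mb C}$, put
$$\varrho(g)=e^{-2(\lambda+\rho)(\xi)}.$$
If $\mc N$ is a twisted polarized Hodge module on $X$, then $S(v,w)\varrho$ is a generalized density on $X$. The form
$$\la v,w\ra=\int_XS(v,w)\varrho\qquad(v,w\in\Gamma(\mc N))$$
is $\f u_0$-invariant. We filter $\Gamma(\mc N)$ by the $\Gamma(F_p\mc N)$. We quote four facts.

\begin{itemize}
\item[(H1)] A polarized Hodge module is an orthogonal sum of Hodge modules that are irreducible as $\mc D$-modules. On such a summand, $F$ is unique up to shift and $S$ up to a scalar. The minimal extension of a unitary connection on a smooth locally closed subvariety is a polarized Hodge module (\cite{s1,s2,ss}). We suppress weights, and fix the overall sign of $S$ so that $(-1)^pS$ is positive on the lowest nonzero piece $F_p$ of each summand.

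\item[(H2)] For a projective morphism $f$, the filtered direct image $f_+$ of a polarized Hodge module is strict. The decomposition theorem and the hard Lefschetz theorem hold. If $\ell$ is the Lefschetz operator, the primitive part $\mc P^{-j}$ of $\mc H^{-j}f_+$ is polarized by a universal constant times $(f_+S)(\ell^j\cdot,\cdot)$ (\cite[Th\'eor\`eme 5.3.1]{s1}, \cite[Chapter 14]{ss}).

\item[(H3)] On $X$ we have $H^i(X,F_p\mc N)=0$ for $i>0$. Suppose $\mc N$ is irreducible, $\Gamma(\mc N)\ne0$, and $F_p\mc N$ is its lowest nonzero piece. Then $\Gamma(F_p\mc N)\neq0$, and $(-1)^p\la,\ra$ is positive definite on it (\cite[Theorems 1.3, 1.6 and \S5]{dv}).

\item[(H4)] An irreducible $V$ with real infinitesimal character equals $\Gamma(\mc M)$ for some $\lambda$, where $\mc M$ is irreducible and is the minimal extension of an equivariant unitary twisted connection on a $K_{\mb C}$-orbit $Q$. This defines $F_\bullet V$ and $\la,\ra$. If $V$ is unitary, it has an involution $\vartheta$ with $\vartheta\xi\vartheta=\theta(\xi)$ for $\xi\in\f g$, which preserves $F_\bullet V$ and acts by $(-1)^p$ on $\gr_pV$ (\cite[Theorem 1.8]{dv}).
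\end{itemize}

\subsection{Verma Modules}

Schmid and Vilonen state in \cite{sv} that they verified their conjecture for irreducible Verma modules, and they suggest that this case should matter for the general one. Here is a proof.

\begin{lem}\label{verma}
Let $M=U(\f n^-)v_0$ be the Verma module of highest weight $-\lambda-\rho$, filtered by $F_p=U_p(\f n^-)v_0$. The $\f u_0$-invariant form with $\la v_0,v_0\ra=1$ polarizes $M$.
\end{lem}
Proof: Give $\bigwedge\f n^-$ the positive form induced by an invariant inner product. Let $d$ be the homology differential on $\bigwedge\f n^-\otimes M$. It is a sum of terms acting on $M$ through $\f n^-$ or trivially. Its formal adjoint $d^*$ acts on $M$ through $\f n^+$ or trivially. Kostant's formula for the Laplacian \cite[Theorem 5.7]{ko} is an identity in $\operatorname{End}(\bigwedge\f n^-)\otimes U(\f g)$. For $x$ of weight $-\lambda-\rho-\beta$ it gives
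\begin{equation}\label{kos}
\la dx,dx\ra+\la d^*x,d^*x\ra=-c\la x,x\ra,\qquad c=(\lambda,\beta)+\tfrac12(\beta,\beta).
\end{equation}
Since $\beta$ is a sum of positive roots, $c>0$ unless $\beta=0$.

Put $M_q=F_q\cap F_{q-1}^\perp$. Let $p\geq1$ and assume the assertion up to $p-1$. Then $F_p=\bigoplus_{q\le p}M_q$. We have $\f n^-F_q\subseteq F_{q+1}$ and $\f n^+F_q\subseteq F_q$. Taking adjoints gives
$$\f n^-M_q\subseteq M_{q+1}\oplus M_q,\qquad \f n^+M_q\subseteq M_q\oplus M_{q-1}\qquad(q<p).$$
Let $d_+$ be the component of $d$ that raises $q$. Then $d_+:\f n^-\otimes M_{p-1}\to M_p$ is onto. Since $d^2=0$, it kills $d_+(\bigwedge^2\f n^-\otimes M_{p-2})$.

Take a nonzero weight vector $y\in M_p$. The form on $\f n^-\otimes M_{p-1}$ is definite. So we can write $y=d_+x$, with $x$ a weight vector orthogonal to $d_+(\bigwedge^2\f n^-\otimes M_{p-2})$. This orthogonality says that $d^*x\in\bigwedge^2\f n^-\otimes M_{p-1}$. Also $dx=y+y'$ with $y'\in M_{p-1}$. By (\ref{kos}),
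$$-\la y,y\ra=c\la x,x\ra+\la y',y'\ra+\la d^*x,d^*x\ra.$$
Each term on the right is zero or has sign $(-1)^{p-1}$, and the first is not zero. Hence $(-1)^p\la y,y\ra>0$. Distinct weight spaces are orthogonal, so the induction is complete. Q.E.D.

\subsection{The Transfer Module}

Let $\mc T=\omega_X^{-1}\otimes\mc D_\lambda^{\rm op}$, filtered by order. It is a left $\mc D$-module whose twist is opposite to ours. For a projective map $f:Z\to X$ with $Z$ smooth of dimension $n$, the filtered direct image is by definition
\begin{equation}\label{push}
f_+\mc N=Rf_*\bigl(\Omega_Z^{\bullet+n}\otimes\mc N\otimes f^*\mc T\bigr).
\end{equation}
In a coordinate chart, $\mc T$ is the sheaf of differential operators. It has the flat Hermitian form
$$S_{\mc T}(P,P')=P\overline{P'}\varrho .$$

\begin{lem}\label{transfer}
The form $S_{\mc T}$ polarizes every fiber of $\mc T$.
\end{lem}
Proof: By $U$-invariance it suffices to look at the origin of the big cell $N^-$. The fiber there is $U(\f n^-)$. Replace $-\lambda-\rho$ in the definition of $\varrho$ by a real weight $\mu$. If $\mu$ is dominant integral, then $\varrho(g)=\|gv_\mu\|^2$ for a unit highest weight vector $v_\mu$. Hence $(P\overline{P'}\varrho)(1)$ is the Shapovalov form of highest weight $\mu$. Both sides are polynomial in $\mu$, so this holds for all $\mu$. Now apply Lemma~\ref{verma}. Q.E.D.\\

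Thus $\mc T$ is a twisted polarized variation of Hodge structure. It has infinite rank, but each Hodge bundle has finite rank. This is enough for harmonic theory.

\subsection{Harmonic Forms}

\begin{defn}
Let $Z$ be a smooth projective variety with a map $f:Z\to X$, and let $D\subset Z$ be a simple normal crossing divisor. Let $\mc L$ be a unitary twisted connection of rank one on $Z\setminus D$, with minimal extension $\mc L_{\min}$. The irreducible constituents of the modules $\mc H^kf_+\mc L_{\min}$ are said to be of rank one origin.
\end{defn}

\begin{thm}\label{hr}
Let $\mc N$ be a twisted polarized Hodge module on $X$ whose irreducible summands are of rank one origin. Then $\la,\ra$ polarizes $\Gamma(\mc N)$.
\end{thm}
Proof: Let $\mc P^{-j}$ be a primitive part of $f_+\mc L_{\min}$. It suffices to show that some nonzero multiple of $\la,\ra$ polarizes $\Gamma(\mc P^{-j})$. Indeed, this property passes to orthogonal summands. By (H1) and (H2), each summand of $\mc N$ is such a summand up to shift and scalar. Then (H3) shows that the multiple can be taken to be $1$.

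{\it Step 1: the logarithmic complex.} We discard the components of $D$ around which $\mc L$ has trivial monodromy. Let $\bar{\mc L}$ be the extension with residues in $(0,1)$. The Hodge filtration of $\mc L_{\min}$ is generated by $\bar{\mc L}(D)$. The inclusion of $\Omega^\bullet(\log D)\otimes\bar{\mc L}$ in its de Rham complex is a filtered quasi-isomorphism \cite[\S3.11]{s2}. It remains one after tensoring with $f^*\mc T$, whose graded pieces are locally free.

Let $C$ be the total complex of smooth $(0,s)$-forms on $Z$ with values in $\Omega^r(\log D)\otimes\bar{\mc L}\otimes f^*\mc T$. Let $F_pC$ consist of those with coefficients in $F_{p+r}\mc T$. By (\ref{push}), strictness and (H3),
$$H^{n+k}(C)=\Gamma(\mc H^kf_+\mc L_{\min})$$
as filtered spaces, up to a shift.

Let $\omega_0$ be a K\"ahler form representing $\ell$. Let $S$ be the product form on $\mc W=\mc L\otimes f^*\mc T$, which is an untwisted flat bundle on $Z\setminus D$. The direct image of a pairing is defined by letting the operators in $\mc T$ act on the test function \cite[Chapter 12]{ss}. Here the test function is $\varrho$. So the form on $\Gamma(\mc P^{-j})$ is a constant times
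\begin{equation}\label{cup}
\int_{Z\setminus D}\omega_0^j\wedge S(u\wedge u')\qquad(u,u'\in C^{n-j}\text{ closed}).
\end{equation}
There is no term supported on $D$, because the polarization on $\bar{\mc L}(D)$ is given by locally integrable functions.

{\it Step 2: the K\"ahler identities.} Give $Z\setminus D$ a complete K\"ahler metric of Poincar\'e type, with form $\omega=\omega_0+d\eta$ and $\eta$ bounded. By Lemma~\ref{transfer}, $\mc W$ is the orthogonal sum of the finite rank bundles $\mc W_q=F_q\cap F_{q-1}^\perp$, and $(-1)^qS$ is a metric on $\mc W_q$. Transversality and the flatness of $S$ give the usual decomposition
$$\nabla=\partial+\bar\partial+\Phi+\Phi^*.$$
Here $\partial+\bar\partial$ is the Chern connection of each $\mc W_q$, the $(1,0)$-form $\Phi$ raises $q$ by one, and $\Phi^*$ is its adjoint. On each $\mc W_q$, $\Phi$ is bounded, since it extends smoothly to $Z$.

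Say that an $(r,s)$-form with values in $\mc W_q$ has {\it level} $q-r$. Forms of a given level are sections of a bundle of finite rank. The operator $\nabla''=\bar\partial+\Phi$ preserves the level, and $\nabla'=\partial+\Phi^*$ lowers it by one. Deligne's proof of the K\"ahler identities (\cite[\S2]{zu}) is a local computation. For a given form it involves only finitely many $\mc W_q$, so it applies here. Thus $\nabla'$ and $\nabla''$ have the same Laplacian, and this Laplacian commutes with $\omega\wedge$. In particular
\begin{equation}\label{norm}
\|\nabla'\tau\|^2+\|\nabla'^*\tau\|^2=\|\nabla''\tau\|^2+\|\nabla''^*\tau\|^2
\end{equation}
for compactly supported $\tau$ of one level. By completeness, such forms are dense for the graph norm of $(\nabla'',\nabla''^*)$. So (\ref{norm}) holds for every $L^2$ form of one level whose right side is finite.

Let $\mathrm{Harm}_p$ be the space of $L^2$ forms of level $p$ killed by $\nabla''$ and $\nabla''^*$. By (\ref{norm}) they are killed by $\nabla$ and $\nabla^*$.

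{\it Step 3: harmonic representatives.} We use the $L^2$ Dolbeault lemma for unitary connections (\cite{ti}; see also \cite{mo}). It says that the sheaves of $\mc L$-valued $(r,\bullet)$-forms $\tau$, with $\tau$ and $\bar\partial\tau$ locally $L^2$ on $Z$, form a fine resolution of $\Omega^r(\log D)\otimes\bar{\mc L}$. The statement is local, so we may tensor with $f^*\gr_q\mc T$.

All forms in $C$ are $L^2$. Filtering by $r$, we see that $\gr_pC$ is quasi-isomorphic to the $L^2$ complex of $\nabla''$ in level $p$. This complex therefore has finite dimensional cohomology. Hence $\nabla''$ has closed range, and the cohomology is $\mathrm{Harm}_p$. By completeness, the harmonic projection
$$\mathbf h:F_pC\longrightarrow\bigoplus_{p'\le p}\mathrm{Harm}_{p'}$$
kills exact forms. We have just seen that it is a quasi-isomorphism on each graded piece. So it is a filtered quasi-isomorphism.

Let $u\in F_pC$ be closed. The level $p$ part of $u-\mathbf hu$ equals $\nabla''\tau$ for some $L^2$ form $\tau$ with $\nabla''^*\tau=0$. By (\ref{norm}), $\nabla\tau$ is an $L^2$ limit of forms $\nabla\tau_i$, with $\tau_i$ compactly supported and of level $p$. Subtract $\nabla\tau$ and repeat in level $p-1$. The levels are bounded below, so $u-\mathbf hu$ is a limit of differentials of compactly supported forms.

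Since $\eta$ is bounded, Stokes' theorem on a complete manifold lets us replace $\omega_0$ by $\omega$ in (\ref{cup}). By the last paragraph we may then replace $u,u'$ by $\mathbf hu,\mathbf hu'$. Likewise $\mathbf h(\omega_0\wedge u)=\omega\wedge\mathbf hu$. Therefore $\Gamma(\mc P^{-j})$ is the space of primitive harmonic $(n-j)$-forms, which is graded by level.

{\it Step 4: signs.} Different levels are orthogonal for (\ref{cup}). A primitive form of level $p$ has components of type $(r,n-j-r)$ with values in $\mc W_{p+r}$. The pointwise Hodge--Riemann relation for such a component has sign $(-1)^r$, up to a constant depending only on $n$ and $j$. The form $S$ contributes $(-1)^{p+r}$. The product is $(-1)^p$. Q.E.D.

\section{Part II: The Averaging Integral as a Period}

Let $V=\Gamma(\mc M)$ be as in Theorem~\ref{sig} and (H4). Averaging over $L$ preserves $F_pV$ and does not change $\la,\ra_H$. So we work with $V^L$, and we may assume $V^L\ne0$.

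\subsection{A Family of Hodge Modules}

Let $L_{\mb C}\subseteq H_{\mb C}$ be the connected subgroup with Lie algebra $\f l$. The kernel of $L\to L_{\mb C}$ is central in $G$ and fixes $V^L$. So it acts trivially on $V$, and $\mc M$ is $L_{\mb C}$-equivariant. Put
$$Y=H_{\mb C}/L_{\mb C},\qquad m=\dim Y.$$
This is a smooth affine variety with an invariant algebraic volume form $\Omega$.

The module $\mc O\boxtimes\mc M$ descends along the principal bundle
$$H_{\mb C}\times X\to Y\times X,\qquad(h,x)\mapsto(hL_{\mb C},hx),$$
to an $H_{\mb C}$-equivariant twisted polarized Hodge module $\mc E$. For affine open $Y'\subseteq Y$, a section of $F_p\mc E$ over $Y'\times X$ is a regular $F_pV$-valued function $u$ on the preimage of $Y'$, with $u(hl)=l^{-1}u(h)$. The chain rule gives the action of differential operators.
\begin{itemize}
\item An element $\xi\in\f g$, acting along $X$, sends $u(h)$ to $(\Ad(h^{-1})\xi)u(h)$.
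\item For $\xi\in\f h$, the derivative of $u$ along the curve $h\exp(t\xi)L_{\mb C}$ at $t=0$ is
$\frac d{dt}u(h\exp t\xi)|_{t=0}+\xi u(h)$.
\end{itemize}
The $H_{\mb C}$-invariant global sections of $F_p\mc E$ are the constants $v\in F_pV^L$. Integrating the polarization along $X$ gives the smooth function
$$S_E(u,u')(hL_{\mb C})=\int_XS(u(h),u'(h))(x)\,\varrho(hx).$$
This pairing is equivariant under $U_H=U\cap H_{\mb C}$.

\subsection{Comparison of the Two Integrals}

The change of variables below is the one used by Flensted-Jensen~\cite{fj} for spherical functions.

\begin{lem}\label{period}
There is $c>0$ such that, for $v,w\in V^L$,
$$i^{m^2}\int_YS_E(v,w)\,\Omega\wedge\bar\Omega=c\,\la v,w\ra_H .$$
The integral converges absolutely.
\end{lem}
Proof: Let $\xi\in\f s_0$. It is self-adjoint for $\la,\ra$. The function $t\mapsto S_E(v,w)(\exp(t\xi)L_{\mb C})$ is real analytic, because $\varrho$ is analytic and $X$ is compact. Its $k$-th derivative at $0$ is
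$$\sum_j\binom kj\la\xi^jv,\xi^{k-j}w\ra=\la(2\xi)^kv,w\ra.$$
Hence $S_E(v,w)(u\exp(\xi)L_{\mb C})=\la\pi(\exp2\xi)v,w\ra$ for $u\in U_H$.

By Mostow's decomposition, $(u,\xi)\mapsto u\exp(\xi)L_{\mb C}$ is a diffeomorphism $U_H\times_L\f s_0\to Y$. After translation to the base point, its differential at $(1,\xi)$ is $\cosh\ad\xi$ on $i\f s_0$ and $\sinh(\ad\xi)/\ad\xi$ on $\f s_0$. The Jacobian is therefore
$$\det\nolimits_{\f s_0}\frac{\sinh(\ad2\xi)}{\ad2\xi}.$$
This is the Jacobian of $\exp:\f s_0\to H/L$ at $2\xi$. Q.E.D.

\section{Part III: Behavior at Infinity}

Fix an Iwasawa decomposition $\f h_0=\f l_0\oplus\f a_0\oplus\f n_0$. Let $2\rho_H$ be the trace of $\ad$ on $\f n$.

\subsection{Exponents}

For $\gamma\in\f a_0$, let $\f n_\gamma\subseteq\f g$ be the sum of the positive eigenspaces of $\ad\gamma$. Then $V/\f n_\gamma V$ is a Harish-Chandra module of finite length for the centralizer of $\gamma$. So $\gamma$ has a minimal polynomial on it.

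\begin{lem}\label{exp}
Let $\gamma\ne0$ be dominant for $\f n$. Every eigenvalue $\mu$ of $\gamma$ on $V/\f n_\gamma V$ satisfies $\Re\mu>2\rho_H(\gamma)$.
\end{lem}
Proof: Put $a_t=\exp(-t\gamma)$. Let $\phi$ be a $K$-finite matrix coefficient. Its left and right derivatives $\phi'$ are again of this kind, so they are integrable on $H$. Let $O$ be a small neighborhood of $1$ in $H$. Sobolev's inequality bounds $|\phi(a_t)|$ by a finite sum of integrals
$$\int_{O\times O}|\phi'(xa_ty)|\,dx\,dy.$$
The image of $dx\,dy$ in $H$ has density at most a constant times $e^{-2t\rho_H(\gamma)}$, since $\Ad a_t$ contracts volume in $\f n_0$ by this factor. Its support leaves every compact set. Hence
\begin{equation}\label{decay}
\phi(a_t)=o(e^{-2t\rho_H(\gamma)})\qquad(t\to+\infty).
\end{equation}

Now let $v\in V$, and let $w$ be a smooth vector of the contragredient. Then $w(\pi(a_t)v)$ has an asymptotic expansion in exponential polynomials, whose coefficients are continuous in $w$ \cite[Theorem 4.4.3]{wa}. The terms that violate (\ref{decay}) vanish for $K$-finite $w$, hence for all $w$. So (\ref{decay}) holds for these coefficients too.

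Let $P$ be the parabolic subgroup of $G$ with nilradical $\f n_\gamma$, and let $\bar N_\gamma$ be the opposite unipotent radical. Choose an irreducible quotient $\sigma$ of $V/\f n_\gamma V$ on which $\gamma$ acts by $\mu$. Frobenius reciprocity embeds $V$ in the unnormalized induction of $\sigma$, say $v\mapsto f_v$, with $f_v(1)\neq0$ for some $v$. By the Casselman--Wallach theorem, each $\psi\in C_c^\infty(\bar N_\gamma)\otimes\sigma^\vee$ defines a smooth vector $w$ with
$$w(\pi(a_t)v)=e^{-t\mu}\int_{\bar N_\gamma}\psi(\bar n)\bigl(f_v(a_t^{-1}\bar na_t)\bigr)\,d\bar n.$$
Since $a_t^{-1}\bar na_t\to1$, the integral has a nonzero limit for suitable $\psi$. Compare with (\ref{decay}). Q.E.D.

\subsection{A Compactification}

Let $A,N\subseteq H_{\mb C}$ be the connected subgroups with Lie algebras $\f a,\f n$. Let $A_L$ be the finite group $A\cap L_{\mb C}$. The map $(n,a)\mapsto naL_{\mb C}$ identifies $N\times A/A_L$ with an open subset of $Y$. On it $\Omega=a^{-2\rho_H}dn\,da$.

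Subdivide the closed dominant chamber of $\f a_0$ by the kernels of the weights of $\f a$ on $\f g$. By the theory of toroidal embeddings and their local structure theorem \cite[\S\S26, 29]{tim}, a refinement of this fan gives a smooth projective equivariant compactification $\bar Y$ of the following kind. Let $\gamma_1,\dots,\gamma_r$ be the primitive generators of a maximal cone, and let $z_1,\dots,z_r$ be the dual characters of $A/A_L$. These define an open chart $N\times\mb C^r\subseteq\bar Y$. In it the boundary $\partial Y$ has the equation
$$z=z_1\cdots z_r=0.$$
The $H_{\mb C}$-translates of these charts cover $\bar Y$. In a chart, up to a constant,
$$\Omega=\varpi\,dn\,dz_1\cdots dz_r,\qquad \varpi=a^{-2\rho_H}z^{-1}.$$

Let $\mc E_*$ be the meromorphic extension of $\mc E$ to $\bar Y\times X$. Let $\bar{\mc E}\subseteq\mc E_*$ be the minimal extension. It is a polarized Hodge module by (H1).

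\subsection{A Functional Equation}

The next lemma reads the boundary behavior of $\mc E$ from the Jacquet modules of $V$. This kind of link goes back to Emerton, Nadler and Vilonen~\cite{env}.

\begin{lem}\label{bfun}
Let $v\in V^L$ and fix a chart. There are sections $u_1=\varpi v,u_2,\dots,u_l$ of $\mc E_*$, and a polynomial $b$ whose roots have negative real part, such that
\begin{equation}\label{bs}
b(s)\,u_iz^s=\sum_jP_{ij}(s)\,u_jz^{s+1}\qquad(1\le i\le l).
\end{equation}
Here the $P_{ij}$ lie in $\mc A=\mc D(N\times\mb C^r)\otimes U(\f g)[s]$.
\end{lem}
Proof: Let $\chi$ be a character of $A$, and let $w\in V$ transform under $A_L$ by $\chi^{-1}$. Then $na\mapsto a^\chi w$ is a section of $\mc E$. Write
$$[\chi,w]=\varpi a^\chi w\,z^s.$$
Let $\xi_\beta\in\f g$ have $\f a$-weight $\beta$. The rules of Part II give
\begin{align}
(\Ad(n)\xi_\beta)\,[\chi+\beta,w']&=[\chi,\xi_\beta w'],\label{r1}\\
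\partial_{z_i}z_i\,[\chi,w]&=\bigl(s+\chi(\gamma_i)-2\rho_H(\gamma_i)\bigr)[\chi,w]+[\chi,\gamma_iw].\label{r2}
\end{align}
Put $\epsilon=1/|A_L|$, so that every $\chi(\gamma_i)$ lies in $\epsilon\mb Z$. For $c\in(\epsilon\mb Z_{\ge0})^r$, let $R^c$ be the $\mc A$-module generated by the $[\chi,w]$ with $\chi(\gamma_i)\ge c_i$ for all $i$.

By the choice of fan, no weight $\beta$ changes sign on our cone. Let $\f q$ be the sum of the weight spaces that are nonnegative on it. Then $\f g=\f q+\f k$. So $V=U(\f q)V_0$ for a finite dimensional $K$-stable subspace $V_0$. By (\ref{r1}), $R^0$ is generated by the $[\chi,w]$ with $w\in V_0$ and $0\le\chi(\gamma_i)<1$. Thus it has finitely many generators $u_jz^s$, and we include $\varpi vz^s$ among them. The $u_jz^{s+1}$ then generate $R^{(1,\dots,1)}$.

Let $c'$ be obtained from $c$ by adding $\epsilon$ to $c_i$. The quotient $R^c/R^{c'}$ is generated by the $[\chi,w]$ with $\chi(\gamma_i)=c_i$. For these, the left side of (\ref{r2}) lies in $R^{c'}$. So in the quotient
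$$[\chi,\gamma_iw]=(2\rho_H(\gamma_i)-c_i-s)[\chi,w].$$
Let $b_i$ be the minimal polynomial of $\gamma_i$ on $V/\f n_{\gamma_i}V$. Then $b_i(\gamma_i)w$ is a sum of terms $\xi_\beta w'$ with $\beta(\gamma_i)>0$. Such $\beta$ are nonnegative on the cone, so (\ref{r1}) gives $[\chi,b_i(\gamma_i)w]\in R^{c'}$. Therefore
$$b_i\bigl(2\rho_H(\gamma_i)-c_i-s\bigr)R^c\subseteq R^{c'}.$$
By Lemma~\ref{exp}, the roots of this polynomial in $s$ have negative real part. Let $b$ be the product of these polynomials along a chain from $0$ to $(1,\dots,1)$. Q.E.D.

\begin{lem}\label{extend}
The $u_j$ are sections of $\bar{\mc E}$. If $v\in F_pV^L$, then $v\Omega$ extends to a global section of $\Omega^m_{\bar Y}\otimes F_p\bar{\mc E}$.
\end{lem}
Proof: The module $\mc E_*[s]z^s$ has the Kashiwara--Malgrange filtration $\mathsf V^\alpha$. It is decreasing, exhaustive and discretely indexed by $\mb R$. In the convention of \cite[\S2]{dly}, $s+\alpha$ is nilpotent on $\gr^\alpha_{\mathsf V}$, and $s\mapsto s+1$ maps $\mathsf V^\alpha$ into $\mathsf V^{\alpha+1}$. If $uz^s\in\mathsf V^{>0}$, then $u\in\bar{\mc E}$. If moreover $u\in F_p\mc E$ off the boundary, then $u\in F_p\bar{\mc E}$ \cite[\S3.2]{s1}.

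Choose $\alpha$ with all $u_jz^s\in\mathsf V^\alpha$. By (\ref{bs}), $b(s)$ kills their images in $\gr_{\mathsf V}^\alpha$. If $\alpha\le0$, then $b(-\alpha)\ne0$, so these images vanish. Repeating this, we get $u_jz^s\in\mathsf V^{>0}$. This proves the lemma on each chart. It follows on the translates because $v\Omega$ is $H_{\mb C}$-invariant. Q.E.D.

\section{Part IV: Signature and Unitarity}

\subsection{The Cohomology of $\bar Y$}

Let $q:\bar Y\times X\to X$ be the projection. Let $E$ be the sheaf direct image of $\bar{\mc E}$ on $\bar Y$. Integration along $X$ extends $S_E$ to a pairing on $E$ with values in distributions. Twisted $\mc D$-modules on $X$ have no higher cohomology, so
$$W:=\Gamma(\mc H^0q_+\bar{\mc E})=\mb H^m(\bar Y\times X,\Omega_{\bar Y}^\bullet\otimes\bar{\mc E})=\mb H^m(\bar Y,\Omega^\bullet_{\bar Y}\otimes E).$$
By (H2) and (H3), we can index the Hodge filtration so that $F_pW$ is the image of the hypercohomology of $\Omega_{\bar Y}^\bullet\otimes F_{p-m+\bullet}\bar{\mc E}$. Classes in $W$ are represented by closed smooth $m$-forms with coefficients in $E$. Put
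$$\la\alpha,\alpha'\ra_W=i^{m^2}\int_{\bar Y}S_E(\alpha\wedge\alpha').$$
Let $W^{\rm pr}\subseteq W$ be the kernel of the wedge product with a K\"ahler form on $\bar Y$ representing an ample class.

\begin{lem}\label{wpol}
The form $\la,\ra_W$ polarizes $W^{\rm pr}$.
\end{lem}
Proof: The space $W^{\rm pr}$ is $\Gamma(\mc P^0)$, where $\mc P^0$ is the primitive part of $\mc H^0q_+\bar{\mc E}$. By (H2), a universal multiple of $\la,\ra_W$ is the integral of a polarization of $\mc P^0$. To see that the multiple is positive, replace $\bar Y$ by an abelian variety of dimension $m$, and $\bar{\mc E}$ by $\mc O\boxtimes\mc M$. The holomorphic volume form then gives a copy of $(\mc M,F)$ in $\mc P^0$. On it our pairing is a positive multiple of $S$.

By Theorem~\ref{hr}, it remains to show that the summands of $\mc P^0$ are of rank one origin. Regard $Q$ as a homogeneous space for the image of $K_{\mb C}$ in $G_{\mb C}$. Replacing the stabilizer by its identity component gives a finite cover $\tilde Q\to Q$. On $\tilde Q$, the connection defining $\mc M$ is a sum of copies of one equivariant connection of rank one. This induces a rank one connection $\mc L$ on $H_{\mb C}\times_{L_{\mb C}}\tilde Q$. Choose a smooth projective compactification $Z$ of this variety, with simple normal crossing boundary, that maps to $\bar Y\times X$. By the decomposition theorem, $\bar{\mc E}$ is a summand of the direct image of $\mc L_{\min}$. Now apply $q_+$. Q.E.D.\\

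By Lemma~\ref{extend}, each $v\in F_pV^L$ has a class $[v]=[v\Omega]\in F_pW$. This class is primitive, because $v\Omega$ has type $(m,0)$.

\begin{lem}\label{key}
\begin{enumerate}
\item For $v,w\in V^L$ we have $\la[v],[w]\ra_W=c\la v,w\ra_H$.
\item For each $\alpha\in F_pW$ there is $w\in F_pV^L$ such that $\la[v],\alpha\ra_W=\la[v],[w]\ra_W$ for all $v\in V^L$.
\end{enumerate}
\end{lem}
Proof: Let $\varphi$ be the squared norm of the canonical section of $\mc O(\partial Y)$, for a $U_H$-invariant metric. Let $\alpha$ be a smooth $m$-form on $\bar Y$ with coefficients in $E(*\partial Y)$, so that poles along $\partial Y$ are allowed. For $\Re s\gg0$ put
$$\zeta_v(\alpha,s)=i^{m^2}\int\varphi^sS_E(v\Omega\wedge\alpha).$$
The distributions involved have finite order, so this depends only on their restrictions to $Y$.

We continue $\zeta_v$ by Bernstein's method. A partition of unity on $\bar Y\times X$ writes it as a sum of terms
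$$J(s)=\int S(u_1,u')\,|z|^{2s}\bar z^{-e}\phi_s .$$
Here $u'$ is a local section of $\bar{\mc E}$, $e\ge0$ is the pole order, and $\phi_s$ is a test density, entire in $s$. Put $b^{(k)}(s)=b(s)b(s+1)\cdots b(s+k-1)$. Iterating (\ref{bs}) gives
$$b^{(k)}(s)\,u_1z^s=\sum_jP_j(s)\,u_jz^{s+k}.$$
The $P_j$ are holomorphic operators. Writing $P_j^t$ for their transposes, we get
$$b^{(k)}(s)J(s)=\sum_j\int S(u_j,u')\,|z|^{2s}z^k\bar z^{-e}\,P_j(s)^t\phi_s .$$
The $u_j$ do not depend on $k$. So for large $k$ the right side is holomorphic for $\Re s>-1$. Hence $\zeta_v(\alpha,s)$ is holomorphic in a neighborhood of $\Re s\ge0$.

Suppose $e=0$. At $s=0$ the right side equals $b^{(k)}(0)\int S(u_1,u')\phi_0$, because $\sum_jP_j(0)z^ku_j=b^{(k)}(0)u_1$ in $\bar{\mc E}$. Therefore
\begin{equation}\label{zero}
\zeta_v(\alpha,0)=\la[v],\alpha\ra_W\qquad\text{for closed $\alpha$ without poles.}
\end{equation}
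Take $\alpha=w\Omega$. By Lemma~\ref{period}, the integral over $Y$ converges absolutely for $\Re s\ge0$. Letting $s\to0^+$ proves the first assertion.

Let $\tau$ be an $(m-1)$-form with poles. The form $\partial\log\varphi\wedge\tau$ is again a smooth form with poles. Stokes' theorem gives
$$\zeta_v(\nabla\tau,s)=\pm s\,\zeta_v(\partial\log\varphi\wedge\tau,s).$$
So $\zeta_v(\nabla\tau,0)=0$. Thus $\zeta_v(\alpha,0)$ depends only on the class of $\alpha$ in the algebraic de Rham cohomology of $Y$ with coefficients in $E$.

Now let $\alpha\in F_pW$. Its restriction to $Y$ comes from the hypercohomology of $\Omega_Y^\bullet\otimes F_{p-m+\bullet}\mc E$ on $Y\times X$. The terms of this complex have no higher cohomology, by (H3) and because $Y$ is affine. So the restriction is the class of $u\Omega$, for a global section $u$ of $F_p\mc E$. The functional $u\mapsto\zeta_v(u\Omega,0)$ is $U_H$-invariant, and the translates of $u$ span a finite dimensional space. We may therefore replace $u$ by its average over $U_H$. This average is $H_{\mb C}$-invariant, so it is a constant $w\in F_pV^L$. It does not depend on $v$. The second assertion follows from (\ref{zero}). Q.E.D.

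\subsection{Proof of the Signature Theorem}

By Lemma~\ref{wpol}, $W^{\rm pr}$ is an orthogonal sum $\bigoplus W_p$, with $F_pW^{\rm pr}=\bigoplus_{p'\le p}W_{p'}$. The form is definite of sign $(-1)^p$ on $W_p$. Let $I_p\subseteq F_pW^{\rm pr}$ be the image of $F_pV^L$. We claim that
$$I_p=I_{p-1}\oplus(I_p\cap W_p).$$
By induction, $I_{p-1}$ is a graded subspace, so the form is nondegenerate on it. Let $v\in F_pV^L$. After subtracting an element of $F_{p-1}V^L$, we may assume $[v]\perp I_{p-1}$. By Lemma~\ref{key}(2), $[v]$ is then orthogonal to all of $F_{p-1}W$. Hence $[v]\in W_p$, which proves the claim.

So $\la,\ra_W$ polarizes $\bigcup I_p$. In particular it is nondegenerate there. By Lemma~\ref{key}(1), this union is $I$, with its filtration and with a positive multiple of $\la,\ra_H$. Theorem~\ref{sig} follows. Q.E.D.

\subsection{Proof of the Main Theorem}\label{pfmain}

Replacing $v$ by its average over $L$ does not change $(v,v)_H$. For $L$-fixed $v$, the integral over $H$ is a positive multiple of the integral over its identity component. The restriction of $\pi$ to the identity component of $G$ is a finite orthogonal sum of irreducible representations. So we may assume that $G$ and $H$ are connected.

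Let $\vartheta$ be as in (H4). It acts by a sign on the lowest piece of $V$. The $\f u_0$-invariant form is unique up to a scalar, so $\vartheta$ preserves $\la,\ra$. The form $\la v,\vartheta w\ra$ is $\f g_0$-invariant, and it is positive on the lowest piece. After scaling, it is the unitary inner product. Hence
$$(v,w)_H=\la v,\vartheta w\ra_H.$$
We have $\la\pi(h)\vartheta v,\vartheta w\ra=\la\pi(\theta h)v,w\ra$, and $\theta$ preserves $H$ and its Haar measure. So $\vartheta$ preserves $\la,\ra_H$.

It follows that $\vartheta$ acts on $I$ and preserves each $I_p\cap I_{p-1}^\perp$. This space is a quotient of $\gr_pV$, so $\vartheta$ acts on it by $(-1)^p$. Let $\sum v_p$ be the image of $v$ in $I$, decomposed along these spaces. By Theorem~\ref{sig},
$$(v,v)_H=\sum_p(-1)^p\la v_p,v_p\ra_H\ge0.$$
Q.E.D.

\subsection{Theta Lifts}

Let $H$ and $H'$ be commuting reductive subgroups of $G$. Let $\Pi$ and $\sigma$ be irreducible unitary Harish-Chandra modules of $G$ and $H$. The full lift $\Theta(\sigma)$ is the space of $(\f h,L)$-coinvariants of $\Pi\otimes\bar\sigma$. It is an $(\f h',K\cap H')$-module.

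\begin{cor}
Suppose that $\Pi$ and $\sigma$ have real infinitesimal character, and that Li's integral
$$\int_H(\Pi(h)\phi,\psi)\,(u,\sigma(h)v)\,dh\qquad(\phi,\psi\in\Pi;\ u,v\in\sigma)$$
always converges absolutely. Then it defines a positive semidefinite invariant form on $\Theta(\sigma)$. Suppose further that this form is nonzero, and that $\Theta(\sigma)$ has finite length and a unique maximal submodule. Then the irreducible quotient of $\Theta(\sigma)$ is unitary.
\end{cor}
Proof: Apply Theorem~\ref{main} to $\Pi\boxtimes\bar\sigma$ and the diagonal copy of $H$ in $G\times H$. The form factors through the coinvariants, by the invariance of Haar measure. It is invariant under $(\f h',K\cap H')$ because $H'$ commutes with $H$. Under the further hypotheses, the quotient by its radical is nonzero, unitary and of finite length. It is therefore semisimple, and so it is the irreducible quotient. Q.E.D.\\

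For the oscillator representation, this covers every unitary $\sigma$ with real infinitesimal character in the semistable range of \cite{he}. It applies equally to the minimal representation of an exceptional group and any dual pair in that group.

\subsection{Products of Matrix Coefficients}

\begin{cor}
Let $\pi_1,\dots,\pi_k$ be irreducible unitary representations of $G$ with real infinitesimal character. Suppose that the $K$-finite coefficients of $\pi_j$ lie in $L^{p_j}(G)$, where $\sum1/p_j\ge1$. Then
$$\int_G\bigl((\pi_1\otimes\cdots\otimes\pi_k)(g)v,v\bigr)\,dg\ge0$$
for every $v$ in the tensor product of the Harish-Chandra modules.
\end{cor}
Proof: The coefficients are bounded, so H\"older's inequality gives integrability. Apply Theorem~\ref{main} to the diagonal subgroup of $G^k$. Q.E.D.\\

The method of \cite{he,hls} requires a splitting of the factors into two groups, each with a tempered tensor product. Three nontempered representations with coefficients in $L^3(G)$ admit no such splitting.

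\end{document}
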